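\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[text={15cm,22cm}]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\begin{document}
\title{Dual vectors and collusion in first-price auctions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Before a first-price auction with independent private values, bidders may communicate through a mediator and exchange side payments, but they cannot commit to their bids. We show that they gain nothing: the seller's expected revenue and the bidders' surplus are those of the competitive equilibrium. This holds for any number of symmetric bidders and any bounded distribution of values. It also holds for asymmetric bidders with atomless distributions, if the reserve price excludes each of them with positive probability. The result was known for two symmetric bidders with two possible values. The proofs construct dual vectors, as in the theory of dual reduction.
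\end{abstract}

\section{Introduction}
A bidding ring is a group of buyers who coordinate before an auction. At a second-price auction, a ring can suppress all competition among its members (Graham and Marshall, 1987). At a first-price auction, it can do so if it controls their bids (McAfee and McMillan, 1992), but not if it can only collect reports, arrange side payments and recommend bids (Marshall and Marx, 2007). Can such a ring gain anything at all? Lopomo, Marx and Sun (2011) showed by linear programming duality that it cannot when there are two symmetric bidders, two possible values and a vanishing bid increment. For richer environments they gave numerical evidence. To our knowledge, the question has remained open even for two bidders with uniform values and no side payments, where it asks for the communication equilibria of the textbook auction.

Neighbouring results do not decide it. A mediator who \emph{knows} the values can lower the price (\=Azacis and Vida, 2015; Bergemann, Brooks and Morris, 2017). Feldman, Lucier and Nisan (2016) study correlated equilibria under complete information. Ahunbay and Bichler (2025) use duality to obtain uniqueness of Bayesian coarse correlated equilibria, under restrictions on the prior or on the strategies, in a model without reports. Pavlov (2023) treats communication in all-pay auctions.

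This article answers the question in the negative. Our tool is the dual vectors which underlie dual reduction (Myerson, 1997), and which Viossat (2008) uses to study games with a unique correlated equilibrium. Section \ref{sec:basics} defines ring equilibria and introduces the family of deviations on which the proofs rest. Section \ref{sec:asym} deals with asymmetric bidders and a binding reserve price: for atomless distributions, a ring changes neither the winner nor the price. Section \ref{sec:sym} deals with symmetric bidders. There the reserve price and the distribution of values are arbitrary, and the result extends to approximate equilibria and small bid increments. One limiting argument is left to the appendix.\\

\textbf{Notations.} One object is offered to $n\geq 2$ risk-neutral bidders. Their values are private and independent, and the value of bidder $i$ has distribution function $F_i$ on $[0,1]$. We work with quantiles: bidder $i$ has a \emph{type} $t_i$, uniform on $(0,1)$, and value $v_i(t_i)$, where
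\[v_i(t)=\min\{x : F_i(x)\geq t\}.\]
The function $v_i$ is nondecreasing and left-continuous, and $v_i(t)\leq x$ if and only if $t\leq F_i(x)$. The reserve price is $r\geq 0$. We let $p_i=F_i(r)$ and assume $p_i<1$.

Each bidder either abstains or bids in $[r,M]$, where the cap $M>1$ is arbitrary. Abstention counts as lower than any bid. The highest bidder wins and pays her bid. Ties are broken by any lottery depending on the bids.

We denote by $w$ the winner, by $T$ her type, by $V$ her value and by $B$ the price. If nobody bids, we set $w=T=0$ and $V=B=r$. We write $a\vee b=\max(a,b)$, $a^+=a\vee 0$ and $V^*=r\vee\max_i v_i(t_i)$. Thus $V\leq V^*$.

\section{Basics of rings and dual vectors}
\label{sec:basics}

\textbf{Ring equilibria.} In a \emph{mechanism}, each bidder privately reports a type to a mediator. The mediator draws a profile of actions, from a distribution depending measurably on the reports, and privately recommends to each bidder her own action. He also makes side payments. These may depend on all reports and on his draw, but not on what happens at the auction. We impose neither budget balance nor participation constraints.

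Probabilities and expectations refer to truthful and obedient play. Let $\tau_i(s)$ be the expected side payment received by bidder $i$ when she reports $s$. We assume that $\tau_i$ is bounded and write $\bar\tau_i=\int_0^1\tau_i$. The payoff of type $t$ is
\begin{equation}
\label{eq:U}
U_i(t)=a_i(t)+\tau_i(t),\quad\mbox{where}\quad a_i(t)=\E\left[(V-B)\one_{\{w=i\}}\mid t_i=t\right].
\end{equation}
For $x\in[0,1]$, let $u_i(x)$ be the supremum of the payoffs that bidder $i$ could obtain with value $x$, by choosing a report and then an action as a function of her recommendation. The function $u_i$ is nondecreasing and $1$-Lipschitz, and $u_i(v_i(t))\geq U_i(t)$.\\

\noindent\emph{Definition.} A mechanism is a \emph{ring equilibrium} if $U_i(t)=u_i(v_i(t))$ for every $i$ and almost every $t$.\\

Without side payments, this is a communication equilibrium (Myerson, 1982; Forges, 1986). By the revelation principle, every equilibrium of a game in which the bidders exchange messages and money before the auction induces a ring equilibrium. Rings that include only some of the bidders are covered too, provided that outsiders play best responses: an outsider's recommendation then depends on her own report only.

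Adding a constant to $\tau_i$ affects no incentive. We therefore \emph{normalize side payments so that} $\sup_s\tau_i(s)=0$. Since a bidder may send any report and then abstain,
\begin{equation}
\label{eq:norm}
\tau_i\leq 0\leq u_i .
\end{equation}
Accordingly, the conclusion ``$\tau_i=0$'' below means that side payments are, in expectation, lump sums.\\

\textbf{Dual vectors.} In a finite game, a deviation plan tells a player what to do instead of each recommendation. A profile of plans is a dual vector if, at every strategy profile, the players' gains from applying their plans unilaterally have a nonnegative sum (Hart and Schmeidler, 1989; Nau and McCardle, 1990; Myerson, 1997). No correlated equilibrium can then use a profile at which this sum is positive. Dual reduction views the plans as Markov chains and keeps their stationary strategies. Viossat (2008) shows, by means of what he calls strong dual vectors, that a suitable reduction removes all profiles unused by correlated equilibria. If the correlated equilibrium is unique, nothing else remains.

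We take this as a recipe for proving uniqueness. We look for plans which leave competitive bids unchanged, and whose total gain is positive at other outcomes. Private information brings three adjustments.\footnote{Myerson (2024) extends dual reduction to finite games with senders and receivers. Our proofs use no result of the finite theory.} Plans include false reports. The gains of different types may receive different weights. Finally, since the mediator does not choose the types, we may add to the total gain any function of the types with mean zero.\\

\textbf{A family of deviations.} Say that a bidder \emph{raises to $b$} if she bids $b$ whenever her recommendation is lower than $b$, and obeys otherwise. These are the uniform upward deviations of Bergemann, Brooks and Morris (2017). We combine them with false reports. Given a threshold $y$, the types above $y$ report truthfully and raise to $b$, while type $y$ reports a uniform draw from $(0,y)$ and raises to $b$. Giving weight $y$ to the latter deviation yields:

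\begin{lemma}
\label{lm:raise}
Let $y\in(p_i,1)$, $b\in[r,v_i(y)]$ and $X_i=v_i(t_i\vee y)$. In any mechanism,
\begin{equation}
\label{eq:raise}
\E\, u_i(X_i)\geq\bar\tau_i+\E\left[(X_i-B\vee b)\one_{\{w=i\text{ or }B\leq b\}}\right].
\end{equation}
\end{lemma}
\begin{proof}
Let $b'\in(b,M]$. Suppose that bidder $i$, with value $X_i$, reports $t_i$ and raises to $b'$. Given $t_i$, this yields at most $u_i(X_i)$. As types are independent, recommendations and side payments are distributed as under truthful play. When her bid is unchanged, we may also use the same draw of the tie-breaking lottery.

If $w=i$ or $B\leq b$, she wins and pays $B\vee b'$. In all other cases she either loses or wins at price $b'$, and so earns at least $b-b'$. Her expected payoff is thus at least the right hand side of (\ref{eq:raise}) minus $b'-b$. Let $b'$ decrease to $b$.
\end{proof}

If the mediator recommends increasing competitive bids, and $b$ is the competitive bid of type $y$, then every deviator ends up making her own competitive bid. This is the stationarity we were looking for. It remains to choose weights for the thresholds $y$.

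\section{Asymmetric bidders}
\label{sec:asym}
In this section we assume that, for every $i$, $p_i>0$ and $F_i$ has no atom above $r$. The first condition holds for any positive reserve price if all supports contain $0$. It also holds if each bidder is absent with some small probability. We need neither densities nor common or connected supports.

A \emph{competitive equilibrium} is a Bayesian Nash equilibrium $(\beta_i)$ of the auction without communication, in which $\beta_i$ is a nondecreasing function of the type and exactly the types $t\leq p_i$ abstain.\footnote{For independent private values with atomless distributions and bounded supports, there is an equilibrium in which nobody bids above her value, whatever the tie-breaking rule (Jackson and Swinkels, 2005; see also Lebrun, 1996). Our case reduces to this one by spreading the mass $p_i$ strictly below $r$. Monotonicity follows from the usual argument, recalled in the proof of lemma \ref{lm:comp}(c).} Fix one.

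\begin{theorem}
\label{th:asym}
In every ring equilibrium, $\tau_i=0$ almost everywhere for every $i$, and almost surely the following holds. If no value exceeds $r$, then $V=B=r$. Otherwise, the winner is the bidder with the highest competitive bid $\beta_i(t_i)$, and she pays this bid.
\end{theorem}

We begin with some facts on the competitive equilibrium. Let $U_i^*(y)$ be the best-response payoff of type $y$ against $(\beta_j)_{j\neq i}$. For $b\geq r$, let
\[G_i(b)=\PP(\beta_i(t_i)<b),\qquad G_{-i}=\prod_{j\neq i}G_j,\qquad G=\prod_j G_j,\]
and let $\pi=G(r)=\prod_jp_j>0$. The function $U_i^*$ is nondecreasing and at most $1$. Moreover,
\begin{equation}
\label{eq:br}
U_i^*(y)\geq(v_i(y)-b)\,G_{-i}(b)\quad\forall b\in[r,M].
\end{equation}
In particular, $U_i^*(y)\geq\pi\,(v_i(y)-r)>0$ for $y>p_i$.

\begin{lemma}
\label{lm:comp}
(a) For almost every $y>p_i$, $U_i^*(y)=(v_i(y)-\beta_i(y))\,G_{-i}(\beta_i(y))$. Two competitive bids are equal with probability zero.

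(b) For every $b\in[r,M]$,
\[\sum_i\int_{p_i}^1\frac{\one_{\{\beta_i(y)\geq b\}}}{G_{-i}(\beta_i(y))}\,\frac{dy}{y^2}=\frac1{G(b)}-1 .\]

(c) For all but countably many $x>r$, the function $b\mapsto(x-b)G_{-i}(b)$ has at most one maximizer.
\end{lemma}
\begin{proof}
(a) Almost every type $y>p_i$ has a positive payoff, hence bids less than her value. She must then win for sure when no rival bids more than she does, for otherwise a slightly higher bid would be better. If the bids of two bidders had an atom at the same point, then with positive probability both would make this bid while all others abstain, and they cannot both win. So there is no common atom, and almost surely $\beta_i(t_i)$ is not an atom of any rival's bid. Both claims follow.

(b) Let $\nu_i$ be the image under $\beta_i$ of the measure $dy/y^2$ on $(p_i,1)$, plus a unit mass at $+\infty$. Then $\nu_i([b,+\infty])=1/G_i(b)$. Under the product of the $\nu_i$, the set $[b,+\infty]^n$ deprived of the point $(+\infty,\dots,+\infty)$ has measure $1/G(b)-1$. As the $\nu_i$ have no common finite atom, almost every point of this set has a unique smallest coordinate. Splitting the set according to the index of this coordinate gives the left hand side.

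(c) Let $b$ and $b'$ be maximizers for $x$ and $x'$, with $r<x<x'$. Adding the two optimality conditions gives $G_{-i}(b')\geq G_{-i}(b)$. If $b'<b$, then $b'$ is strictly better than $b$ for $x$. Hence $b\leq b'$. Distinct values with several maximizers thus give rise to disjoint open intervals, and there are at most countably many of these.
\end{proof}

Now fix a ring equilibrium. We have $B\leq V$ almost surely, since a bidder may abstain whenever she is told to bid above her value. Together with (\ref{eq:U}) and (\ref{eq:norm}), this gives, for almost every $t$,
\begin{equation}
\label{eq:bounds}
0\leq-\tau_i(t)\leq a_i(t)\leq(v_i(t)-r)^+ .
\end{equation}
The threshold $y$ of bidder $i$ will receive the weight $1/(y^2U_i^*(y))$. The next lemma says that, with these weights, the deviators do not lose side payments on balance.

\begin{lemma}
\label{lm:transfers}
$\displaystyle\int_{p_i}^1\Big(y\tau_i(y)-\int_0^y\tau_i\Big)\frac{dy}{y^2U_i^*(y)}\leq\bar\tau_i$.
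\end{lemma}
\begin{proof}
Let $\theta(y)=\frac1y\int_0^y\tau_i\leq0$ and $k=1/U_i^*$. The integrand is $k\theta'$, which is bounded by (\ref{eq:br}) and (\ref{eq:bounds}). The function $k$ is nonincreasing and at least $1$. So for $\epsilon>p_i$, integration by parts gives
\[\int_\epsilon^1k\theta'=k(1^-)\theta(1)-k(\epsilon^+)\theta(\epsilon)+\int_{(\epsilon,1)}\theta\,d(-k)\leq\theta(1)+k(\epsilon)|\theta(\epsilon)| .\]
By (\ref{eq:bounds}), $|\theta(\epsilon)|\leq(\epsilon-p_i)(v_i(\epsilon)-r)/\epsilon$. The last term is thus at most $(\epsilon-p_i)/(\pi\epsilon)$, which vanishes as $\epsilon$ decreases to $p_i$. Finally, $\theta(1)=\bar\tau_i$.
\end{proof}

We next define the total gain $D$ at an outcome. If $V>r$, let
\[q(y)=\frac{v_w(y)-B}{U_w^*(y)}\quad(y>p_w),\qquad \bar q=\frac1{G_{-w}(B)},\qquad z=G_w(B),\]
and let
\[D=\frac1{G(B)}-\frac{q(T)}{T}+\int_T^z q(y)\,\frac{dy}{y^2},\]
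where the integral is oriented. If $V\leq r$, so that $V=B=r$, let $D=1/\pi$. The following lemma shows that our deviations form a dual vector.

\begin{lemma}
\label{lm:dual}
If $V>r$ and $B\leq V$, then $D\geq\bar q-q(T)\geq0$.
\end{lemma}
\begin{proof}
By (\ref{eq:br}), $q\leq\bar q$. Since $1/G(B)=\bar q/z$,
\[D=\frac{\bar q-q(T)}{z}+\int_T^z\big(q(y)-q(T)\big)\frac{dy}{y^2}.\]
If $z<T$, the integral is at least $-(\bar q-q(T))(1/z-1/T)$, so $D\geq(\bar q-q(T))/T$.

If $T\leq z$, it suffices to show that $q(y)\geq q(T)$ for almost every $y$ in $(T,z)$. For such $y$, the bid $b=\beta_w(y)$ satisfies $b<B\leq V\leq v_w(y)$. By (\ref{eq:br}) and lemma \ref{lm:comp}(a),
\[q(T)\leq\frac{V-B}{(V-b)\,G_{-w}(b)}\leq\frac{v_w(y)-B}{(v_w(y)-b)\,G_{-w}(b)}=q(y).\qedhere\]
\end{proof}

We can now prove theorem \ref{th:asym}. Apply lemma \ref{lm:raise} with $b=\beta_i(y)$, and write $x=v_i(y)$. For almost every $y>p_i$, the left hand side of (\ref{eq:raise}) is $yU_i(y)+\int_y^1U_i$. On the right hand side, the quantity in brackets equals
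\[(V-B)\one_{\{t_i>y\}}+(x-B)\big(\one_{\{t_i\leq y\}}-\one_{\{B\leq b\}}\big)+(x-b)\one_{\{B\leq b\}}\]
if $w=i$, and $\big(x-b+(v_i(t_i)-x)^+\big)\one_{\{B\leq b\}}$ if $w\neq i$. Using (\ref{eq:U}), we get
\begin{multline}
\label{eq:level}
ya_i(y)+y\tau_i(y)-\int_0^y\tau_i\geq(x-b)\,\PP(B\leq b)\\
+\E\left[(x-B)\big(\one_{\{t_i\leq y\}}-\one_{\{B\leq b\}}\big)\one_{\{w=i\}}\right]+\ell_i(y),
\end{multline}
where
\[\ell_i(y)=\E\left[(v_i(t_i)-v_i(y))^+\,\one_{\{w\neq i,\ B\leq\beta_i(y)\}}\right]\geq0 .\]

Divide (\ref{eq:level}) by $y^2U_i^*(y)$, integrate over $(p_i,1)$ and sum over $i$. In the expectation in (\ref{eq:level}), $r\leq B\leq x$ whenever the integrand is nonzero. Hence, by (\ref{eq:br}) and (\ref{eq:bounds}), all terms other than $\ell_i$ remain bounded after division, and Fubini's theorem applies. The terms contribute as follows.
\begin{itemize}
\item The terms $ya_i(y)$ give $\E[\one_{\{V>r\}}\,q(T)/T]$.
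\item The side payments give at most $\sum_i\bar\tau_i$, by lemma \ref{lm:transfers}.
\item The terms $(x-b)\PP(B\leq b)$ give $\E[1/G(B)]-1$, by lemma \ref{lm:comp}(a) and (b).
\item The expectations give $\E[\one_{\{V>r\}}\int_T^zq(y)\,dy/y^2]$. Indeed, except at one point, $B\leq\beta_w(y)$ if and only if $y>z$. A winner with $V=B=r$ contributes nothing, as both indicators then equal $1$.
\end{itemize}
Since $y^2U_i^*(y)\leq1$ and $\PP(V^*=r)=\pi$, we obtain
\begin{equation}
\label{eq:total}
\E\Big[D-\frac1\pi\one_{\{V^*=r\}}\Big]+\sum_i\int_{p_i}^1\ell_i+\sum_i(-\bar\tau_i)\leq0 .
\end{equation}
If $V^*=r$ then $D=1/\pi$. So by lemma \ref{lm:dual}, the quantity in brackets is almost surely nonnegative. The other terms of (\ref{eq:total}) are nonnegative too, hence all of them vanish.

First, $\bar\tau_i=0$, so $\tau_i=0$ almost everywhere. Second, almost surely on $\{V^*>r\}$, we have $D=0$, so that $V>r$ and $q(T)=\bar q$. This equality says that $B$ maximizes $(V-b)G_{-w}(b)$. So does $\beta_w(T)$. As there is no atom above $r$, lemma \ref{lm:comp}(c) gives $B=\beta_w(T)$ almost surely.

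Third, $\ell_i=0$ almost everywhere, and $v_i$ is strictly increasing on $(p_i,1)$. Therefore, almost surely, a loser $i$ with $t_i>p_i$ satisfies $\beta_i(y)<B$ for almost every $y$ in $(p_i,t_i)$. As $\beta_i$ is almost surely continuous at $t_i$, this gives $\beta_i(t_i)\leq B=\beta_w(T)$. The inequality is strict by lemma \ref{lm:comp}(a). This proves the theorem.

\section{Symmetric bidders}
\label{sec:sym}
The above weights are not integrable if the reserve price never binds, as in the textbook model. For symmetric bidders, simpler weights avoid this difficulty and also accommodate atoms. We now assume that $F_i=F$ for all $i$, with \emph{no restriction on $F$}, and we write $v$ and $p$ for $v_i$ and $p_i$. The case $p=0$ is allowed.

For $p\leq\epsilon\leq y\leq1$ with $y>0$, let
\[\beta^\epsilon(y)=\frac1{y^{n-1}}\Big(r\epsilon^{n-1}+\int_\epsilon^y(n-1)s^{n-2}v(s)\,ds\Big),\qquad\beta=\beta^p .\]
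In the standard symmetric equilibrium, types $y\leq p$ abstain and earn $U^*(y)=0$, while types $y>p$ bid $\beta(y)$ and earn $U^*(y)=y^{n-1}(v(y)-\beta(y))$. Let $T^*=\max_it_i$. The competitive price $B^*$ is $\beta(T^*)$ if $T^*>p$, and $r$ otherwise.

\begin{theorem}
\label{th:sym}
In every ring equilibrium:

(a) $V=V^*$ almost surely, and $\tau_i=0$ almost everywhere for every $i$;

(b) $U_i=U^*$ almost everywhere for every $i$;

(c) $B$ has the same distribution as $B^*$;

(d) if $F$ has no atom above $r$, then almost surely every bidder $i$ whose value exceeds $r$ bids $\beta(t_i)$.
\end{theorem}
Thus, for an atomless distribution and no reserve price, the auction has a unique communication equilibrium, up to null sets. Section \ref{sec:eff} proves (a), section \ref{sec:pay} proves (b) and (c), and section \ref{sec:bids} proves (d). Section \ref{sec:approx} turns to approximate equilibria.

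\subsection{Efficiency}
\label{sec:eff}
Consider an arbitrary mechanism, and let
\[U(y)=\sum_iu_i(v(y)),\qquad W(y)=\int_0^yU,\qquad\bar\tau=\sum_i\bar\tau_i\leq0,\]
\[J(b)=\E(b-B)^+,\qquad m(y)=\E\big[V^*\one_{\{T^*\leq y\}}\big].\]
Let $e=\sum_i\int_0^1(u_i\circ v-U_i)$ be the sum of the bidders' best gains from deviating. It is zero in a ring equilibrium, and in general $W(1)=\E[V-B]+\bar\tau+e$.

Let $y\in(p,1)$, $x=v(y)$ and $b\in[r,x]$. Sum (\ref{eq:raise}) over $i$. The winner contributes $V\vee x-B\vee b$, and each loser contributes at least $(x-b)\one_{\{B<b\}}$. If nobody bids, each of the $n$ bidders contributes at least $x-b$. Hence
\begin{equation}
\label{eq:sum}
yU(y)+\int_y^1U\geq\bar\tau+\E[V\vee x-B\vee b]+(n-1)(x-b)\,\PP(B<b),
\end{equation}
or equivalently
\begin{equation}
\label{eq:sum2}
yU(y)-W(y)+e+J(b)-(n-1)(x-b)\,\PP(B<b)\geq\E(x-V)^+ .
\end{equation}
We take $b=\beta^\epsilon(y)$ and give the threshold $y$ the weight $1/y^2$.\footnote{Together with (\ref{eq:norm}), this amounts to a single deviation plan. A type $t\leq\epsilon$ reports a uniform draw from $(0,1)$ and abstains. A type $t>\epsilon$ draws $y\geq\epsilon$ with density $\epsilon/y^2$. If $y<t$, she reports truthfully and raises to $\beta^\epsilon(y)$. Otherwise she reports a uniform draw from $(0,t)$ and raises to $\beta^\epsilon(t)$. In the resulting Markov chain on types, the flows into and out of $t$ both have density $\epsilon/(t\vee\epsilon)$. So the prior is stationary, and side payments cancel, as they do along the cycles of Rochet (1987).}

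\begin{lemma}
\label{lm:phi}
Let $\epsilon\in(p,1)$. For $y\in[\epsilon,1]$, let
\[\Phi_\epsilon(y)=\frac{W(y)-e-J(\beta^\epsilon(y))-m(y)}{y}+y^{n-1}\beta^\epsilon(y).\]
Then
\begin{equation}
\label{eq:sandwich}
-\frac{e+\epsilon^n-p^n}{\epsilon}\leq\Phi_\epsilon(y)\leq\bar\tau-\E[V^*-V]-\E\big(B-\beta^\epsilon(1)\big)^+ .
\end{equation}
\end{lemma}
\begin{proof}
The function $b=\beta^\epsilon$ is absolutely continuous on $[\epsilon,1]$. It satisfies $r\leq b\leq v$ and, almost everywhere, $yb'=(n-1)(v-b)$. For fixed $B$, the derivative of $(b(y)-B)^+$ is $b'(y)\one_{\{B<b(y)\}}$ almost everywhere. By Fubini's theorem, $J\circ b$ is thus absolutely continuous, with derivative $b'\,\PP(B<b)$. Moreover, $m'=ny^{n-1}v$ and $y^nv(y)-m(y)=\E(v(y)-V^*)^+$. Therefore, almost everywhere,
\begin{align*}
y^2\Phi_\epsilon'&=yU-W+e+J(b)-(n-1)(v-b)\,\PP(B<b)-(y^nv-m)\\
&\geq\E(v(y)-V)^+-\E(v(y)-V^*)^+\geq0,
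\end{align*}
by (\ref{eq:sum2}) and because $V\leq V^*$. So $\Phi_\epsilon(\epsilon)\leq\Phi_\epsilon(y)\leq\Phi_\epsilon(1)$.

Since $W(1)-e=\E[V-B]+\bar\tau$, the right hand side of (\ref{eq:sandwich}) is $\Phi_\epsilon(1)$. Since $b(\epsilon)=r$, $J(r)=0$, $W(\epsilon)\geq0$ and $m(\epsilon)-r\epsilon^n\leq\epsilon^n-p^n$, the left hand side is at most $\Phi_\epsilon(\epsilon)$.
\end{proof}

In a ring equilibrium, $e=0$. As $\epsilon$ decreases to $p$, the left hand side of (\ref{eq:sandwich}) tends to $0$, even if $p=0$, and $\beta^\epsilon(y)$ tends to $\beta(y)$ for each $y>p$. The right hand side is a sum of three nonpositive terms. Hence $\bar\tau=0$ and, almost surely, $V=V^*$ and $B\leq\beta(1)$. This proves (a). We also obtain
\begin{equation}
\label{eq:identity}
W(y)-J(\beta(y))=m(y)-y^n\beta(y)\quad\forall y\in(p,1].
\end{equation}

\subsection{Payoffs and prices}
\label{sec:pay}
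We first show that prices are ordered like values.

\begin{lemma}
\label{lm:order}
Let $c=F(x)>p$. In a ring equilibrium, almost surely, $B\leq\beta(c)$ if $T^*\leq c$, and $B\geq\beta(c)$ if $T^*>c$.
\end{lemma}
\begin{proof}
By (a), the events $\{T\leq c\}=\{V\leq x\}$ and $\{T^*\leq c\}=\{V^*\leq x\}$ coincide almost surely, and side payments vanish. So $W(c)=m(c)-\E[B\one_{\{T^*\leq c\}}]$, and (\ref{eq:identity}) becomes
\[\E(\beta(c)-B)^+=\E\big[(\beta(c)-B)\one_{\{T^*\leq c\}}\big].\]
The first integrand is everywhere at least the second, so they are almost surely equal.
\end{proof}

We now prove (b). If $p>0$, letting $y$ decrease to $p$ in (\ref{eq:identity}) gives $W(p)=0$, which settles the types below $p$.

A bidder with value $x$ may report a uniform draw from $(0,c)$ and bid $b$, whatever she is told. So, in any mechanism,
\begin{equation}
\label{eq:fixed}
c\,u_i(x)\geq\int_0^c\tau_i+(x-b)\,\PP(t_i<c,\ B<b)\quad\forall c\in(0,1],\ \forall b\in[r,x].
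\end{equation}
Let $y\in(p,1)$, $x=v(y)$ and $c=F(x)\geq y$. As $v=x$ on $(y,c)$, the definition of $\beta$ gives $U^*(y)=c^{n-1}(x-\beta(c))$. If $\beta(c)<b\leq x$, the probability in (\ref{eq:fixed}) is at least $c^n$, by lemma \ref{lm:order}. Letting $b$ decrease to $\beta(c)$, we get
\begin{equation}
\label{eq:lower}
u_i(v(y))\geq U^*(y).
\end{equation}
If $\beta(c)=x$, this holds because $u_i\geq0$.

For the reverse inequality, note that $\PP(B<\beta(y))\leq c^n$ by lemma \ref{lm:order}. Differentiating (\ref{eq:identity}), and using $\beta'(y)=(n-1)U^*(y)/y^n$, we get for almost every $y>p$:
\[U(y)-nU^*(y)=\beta'(y)\big(\PP(B<\beta(y))-y^n\big)\leq(n-1)\,U^*(y)\Big(\frac{c^n}{y^n}-1\Big).\]
If $c=y$, the right hand side is zero. The other types form countably many intervals, one for each atom of $F$ above $r$. On such an interval, $U$, $U^*$ and $c$ are constant, and we may let $y$ increase to $c$. So $U\leq nU^*$ almost everywhere. Together with (\ref{eq:lower}), this proves (b).

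It follows that $W(y)=\E[(V^*-B^*)\one_{\{T^*\leq y\}}]$, and (\ref{eq:identity}) now reads
\[\E(\beta(y)-B)^+=\E(\beta(y)-B^*)^+\quad\forall y\in(p,1].\]
Thus the continuous functions $\E(b-B)^+$ and $\E(b-B^*)^+$ agree on $[\beta(p^+),\beta(1)]$. They vanish at the left end of this interval, hence below it. They both have slope $1$ above it, since $B$ and $B^*$ are at most $\beta(1)$. So they agree everywhere. Their right derivatives are the distribution functions of $B$ and $B^*$, which proves (c).

\subsection{Losing bids}
\label{sec:bids}
Assume that $F$ has no atom above $r$. On $(p,1)$, the functions $v$ and $\beta$ are then strictly increasing, and $v>\beta$. Lemma \ref{lm:order} applies to every rational $c$ in $(p,1)$. So, almost surely, if $T^*>p$ then the highest type wins and pays $\beta(T^*)$. To prove (d), we show that any other recommendation would carry information worth lying for.

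Fix $i$ and let $Y=\max_{j\neq i}t_j$. Call a type $y$ \emph{regular} if $u_i(v(y))=U^*(y)$. Almost every $t>p$ is regular and such that the above description of the winner and the price holds almost surely given $t_i=t$. Fix such a $t$, and condition on $t_i=t$.

Suppose that the event $A$ that bidder $i$ is not recommended $\beta(t)$ has positive probability. On $A$, almost surely, $Y>t$ and the highest rival bid is $\beta(Y)$. Let $y^*\in[t,1)$ be the essential infimum of $Y$ on $A$. Choose a regular $y\in[t,y^*]$ with $v(y)>\beta(y^*)$: take $y=t$ if $y^*=t$, and $y$ slightly below $y^*$ otherwise. Choose $b$ with $\beta(y^*)<b<v(y)$.

Let type $y$ report $t$, bid $b$ if $A$ occurs, and bid $\beta(y)$ otherwise. If $Y<y$, then almost surely $A$ does not occur and she wins. Indeed, either $y=t$ and she is obeying, or $y>t$ and all rival bids are at most $\beta(t\vee Y)<\beta(y)$. This alone earns her $U^*(y)$. She also earns $v(y)-b>0$ on $A\cap\{\beta(Y)<b\}$, which has positive probability, and she never makes a loss. We may assume that $\tau_i(t)=0$, by (a). So $u_i(v(y))>U^*(y)$, a contradiction. The proof of theorem \ref{th:sym} is complete.

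\subsection{Approximate equilibria and bid increments}
\label{sec:approx}
Say that a mechanism is an \emph{$\eta$-equilibrium} if $\int_0^1(u_i\circ v-U_i)\leq\eta$ for every $i$.

\begin{proposition}
\label{prop:approx}
(a) In every $\eta$-equilibrium, $\E[V^*-V]\leq(n+1)\,\eta^{1-1/n}$.

(b) Along any sequence of $\eta_k$-equilibria with $\eta_k\to0$, the price converges in distribution to $B^*$.
\end{proposition}
For (a), we may assume $0<\eta<1$. Lemma \ref{lm:phi} gives $\E[V^*-V]\leq(n\eta+\epsilon^n-p^n)/\epsilon$, and we let $\epsilon$ decrease to $p\vee\eta^{1/n}$. Part (b) is proved in the appendix.

Suppose for instance that bids are restricted to a grid of mesh $\eta$ containing $r$ and $M$. A ring equilibrium of this auction is an $\eta$-equilibrium of the unrestricted one. Indeed, a deviator loses at most $\eta$ by rounding her bid up to the grid, or by abstaining if the rounded bid exceeds her value. So the bidders' surplus $\E[V-B]$ tends to the competitive surplus as the increment vanishes. This extends the theorem of Lopomo, Marx and Sun (2011) to any number of symmetric bidders and any bounded distribution of values.

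Our results do not cover correlated values. Nor do they cover asymmetric bidders with atoms above the reserve price, or with a reserve price that never binds for one of them. In the last case, the uniqueness theorem of Lebrun (2006) for the competitive equilibrium itself assumes more about the lower tails of the distributions.

\appendix
\section{Proof of proposition \ref{prop:approx}(b)}
The proof of theorem \ref{th:sym}(a)--(c) involves only the joint distribution of $(t_1,\dots,t_n,w,B)$ and the functions $u_i$ and $\tau_i$. Apart from the distribution of the types and the convention that $B=r$ if $w=0$, it uses only the inequalities (\ref{eq:sum}) and (\ref{eq:fixed}), and the relations (\ref{eq:norm}) and $u_i\circ v=a_i+\tau_i$ almost everywhere. We show that all of these hold in the limit.

Index by $k$ the objects attached to the $k$-th mechanism. The functions $u_i^k$ are $1$-Lipschitz with values in $[0,1]$. So any subsequence has a further subsequence along which each $u_i^k$ converges uniformly to some $u_i\geq0$, and the distribution of $(t_1,\dots,t_n,w,B)$ converges weakly. In the limit, types are independent and uniform, and $B=r$ if $w=0$. Define $V$ and $a_i$ from the limit distribution as before, and let $\tau_i=u_i\circ v-a_i$.

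As $v$ has countably many discontinuities, $V$ is an almost surely continuous function of the types and of $w$. Hence the expectation in (\ref{eq:sum}) converges, and $\int_Ia_i^k\to\int_Ia_i$ for every interval $I$. Since $\eta_k\to0$, $U_i^k$ converges to $u_i\circ v$ in $L^1$. Therefore $\int_I\tau_i^k\to\int_I\tau_i$, and in particular $\tau_i\leq0$ almost everywhere.

Finally, (\ref{eq:sum}) and (\ref{eq:fixed}) hold for every $k$. Their probabilities are those of open sets, and they appear on the smaller side with nonnegative coefficients. By the portmanteau theorem, both inequalities hold in the limit. So the limit distribution of $B$ is that of $B^*$. As the initial subsequence was arbitrary, the result follows.

\end{document}
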